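\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{inner}{Restatement of Theorem}
\newenvironment{restate}[1]{\renewcommand\theinner{#1}\inner}{\endinner}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Ot}{\tilde{O}}
\DeclareMathOperator{\herdisc}{herdisc}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}

\title{Tight Bounds for the Hereditary Discrepancy of Unions of Set Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose each of $t$ set systems on the same $n$ elements has hereditary discrepancy at most $h$. How large can the hereditary discrepancy of their union be? The question goes back to S\'os. The best upper bound, due to Jiang and Reis [SOSA'22], is $O(\sqrt{t\lg m\lg n})\cdot h$, where $m$ is the total number of sets, while the known examples give $\Omega(\sqrt t+\lg n)\cdot h$. We prove that the answer is $\Theta(\sqrt t\,\lg(2n/t))\cdot h$ for all $2\le t\le n$. The upper bound allows any number of sets, and the lower bound needs at most $n^2$. Both directions build on Larsen's inequality relating hereditary discrepancy to the $k$'th largest eigenvalue of $A^TA$, where $A$ is the incidence matrix.

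We also study the best known special case, the prefixes of $k$ permutations. We improve the lower bound on their discrepancy from $\Omega(\sqrt k+\lg n)$ to $\Omega(\sqrt{k\lg(2n/k)}+\lg n)$, and we show that their worst-case $\ell_2$-discrepancy is $\Theta(\sqrt{k\lg(2n/k)})$ for all $3\le k\le n$.
\end{abstract}

\section{Introduction}
Let $\cF$ be a family of $m$ subsets of an $n$-element universe, with $m\times n$ incidence matrix $A$. A \emph{coloring} of a set $S$ of elements is a vector $x$ that is $\pm1$ on $S$ and $0$ elsewhere. Writing $x(F)=\sum_{i\in F}x_i$, the discrepancy of $x$ is $\max_{F\in\cF}|x(F)|=\|Ax\|_\infty$, and its $\ell_2$-discrepancy is $\|Ax\|_2/\sqrt m$. Minimizing over colorings of the whole universe gives $\disc(\cF)$ and $\disc_2(\cF)$. The \emph{hereditary discrepancy} $\herdisc(\cF)$ is the least $h$ such that every set $S$ has a coloring of discrepancy at most $h$. The same definitions apply to real matrices. Bansal and Nikolov~\cite{BN} give a recent account of the area.

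\paragraph{Unions of Set Systems.}
One often has to balance several families of sets at once, knowing only that each is easy to balance by itself. S\'os asked whether $\herdisc(\cF_1\cup\cF_2)$ can be bounded in terms of $\herdisc(\cF_1)$ and $\herdisc(\cF_2)$. An example of Hoffman shows that the bound must depend on $n$ (see~\cite{Mat} for the history). The quantitative problem is to determine
$$
U(n,t):=\max\frac{\herdisc(\cF_1\cup\dots\cup\cF_t)}{\max_i\herdisc(\cF_i)},
$$
where the maximum is over set systems on $n$ elements for which the denominator is non-zero.

A much studied special case has $\cF_i$ equal to the prefixes of a permutation, so that $\herdisc(\cF_i)=1$. For $k$ permutations, Spencer, Srinivasan and Tetali~\cite{SST} proved the upper bound $O(\sqrt k\lg n)$. Hadamard matrices give the lower bound $\Omega(\sqrt k)$, and Newman, Neiman and Nikolov~\cite{NNN} refuted a conjecture of Beck by proving $\Omega(\lg n)$ for $k=3$. Franks~\cite{Franks} simplified their proof and found six permutations with $\ell_2$-discrepancy $\Omega(\sqrt{\lg n})$.

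\paragraph{Our Results Overview.}
We determine $U(n,t)$ up to a constant factor for all $2\le t\le n$. The two known losses, $\sqrt t$ and a logarithm, can be forced to multiply, and the number of sets plays no role. For permutations we prove a new lower bound, which is tight for $\ell_2$-discrepancy. We first review the earlier bounds.

\paragraph{Previous Union Bounds.}
Matou\v{s}ek~\cite{Mat} used the determinant lower bound of Lov\'asz et al.~\cite{LSV} to bound the ratio by $O(\sqrt t\,\lg(mn)\sqrt{\lg n})$. Matou\v{s}ek, Nikolov and Talwar~\cite{MNT} sharpened this using factorization norms. The strongest bound of this kind is the following.

\begin{theorem}[Jiang and Reis~\cite{JR}]
If $\cF=\cF_1\cup\dots\cup\cF_t$ has $m$ sets on $n$ elements, then
$\herdisc(\cF)=O(\sqrt{t\lg m\lg n})\cdot\max_i\herdisc(\cF_i)$.
\end{theorem}

With exponentially many sets, this is weaker than the trivial bound $n$ once $t$ is close to $n$, and it exceeds $\sqrt n$ already for $t=2$. For constant $t$, a bound of $O(\lg n)$ that is independent of $m$ follows from the work of Dadush et al.~\cite{DNTT}. As for lower bounds, the rows of a Hadamard matrix give $U(n,t)=\Omega(\sqrt t)$, and examples of P\'alv\"olgyi~\cite{Pal} and of Newman et al.~\cite{NNN} give $U(n,2)=\Omega(\lg n)$. Thus a factor $\lg n$ was open even for polynomially many sets.

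Our starting point is an eigenvalue bound that has no logarithmic loss.

\begin{theorem}[Larsen~\cite{Larsen}]\label{thm:larsen}
Let $A$ be a real $m\times n$ matrix and let $\lambda_k$ be the $k$'th largest eigenvalue of $A^TA$, with $k\le\min\{m,n\}$. Then $\herdisc(A)\ge\frac{k}{2e}\sqrt{\lambda_k/(mn)}$.
\end{theorem}

Larsen proves this by extracting a submatrix of large determinant. He then reads it in reverse: a matrix of small hereditary discrepancy has few expensive directions, and a partial coloring can avoid them. We use both readings.

\paragraph{Our Results.}
The next two theorems show that $U(n,t)=\Theta(\sqrt t\,\lg(2n/t))$.

\begin{theorem}\label{thm:upper}
For any set systems $\cF_1,\dots,\cF_t$ on $n\ge t$ elements,
$$
\herdisc(\cF_1\cup\dots\cup\cF_t)=O\big(\sqrt t\,\lg(2n/t)\big)\cdot\max_i\herdisc(\cF_i).
$$
\end{theorem}

\begin{theorem}\label{thm:lower}
For all $2\le t\le n$, we have $U(n,t)=\Omega(\sqrt t\,\lg(2n/t))$. This is witnessed by systems with at most $n^2$ sets in total.
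\end{theorem}

For the upper bound, Theorem~\ref{thm:larsen} suggests that each system should be granted $n/t$ directions, at an error of $\sqrt t$ times its hereditary discrepancy. Eigenvalues only control averages over the sets, so we prove the corresponding statement for Gaussian measure.

For the lower bound, we build two random systems whose rows come in $L$ levels of doubling size. Each set is a union of at most one row from each level. On any subset of the elements, only $O(1)$ levels of either system are hard to balance. The two systems agree except on a block diagonal, so their \emph{difference} consists of $L$ independent instances. An $\ell_1$ version of Theorem~\ref{thm:larsen} shows that a constant fraction of these have large error on average over their rows. Averages add up over the levels, and eigenvalues multiply when we tensor with a Hadamard matrix. This gives the product $L\sqrt t$. Adding errors over the levels of a hierarchy is an idea from the tree constructions of Kunisky~\cite{Kun} and Li and Nikolov~\cite{LN}. The main work here is to write such a hierarchy as the difference of two easy systems.

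Finally, we prove the following for permutations.

\begin{theorem}\label{thm:perm}
For all $3\le k\le n$, the largest value of $\disc_2$ for the $kn$ prefixes of $k$ permutations of $n$ elements is $\Theta(\sqrt{k\lg(2n/k)})$.
\end{theorem}

Since $\disc\ge\disc_2$, this rules out an upper bound of $O(\sqrt k+\lg n)$ for $k$ permutations. It does not settle their $\ell_\infty$-discrepancy, where a factor of up to $\sqrt{\lg(2n/k)}$ remains open. The systems behind Theorem~\ref{thm:lower} are not permutations, and their own hereditary discrepancy is polynomial in $n/t$.

\section{Eigenvalue and Measure Bounds for Hereditary Discrepancy}
This section proves the two variants of Theorem~\ref{thm:larsen} that we need, one for each of our main theorems.

\subsection{Hereditary $\ell_1$-discrepancy}
The first variant is Larsen's argument with a cross-polytope as the covering body.

\begin{lemma}\label{lem:l1}
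Let $M$ be a real $n\times n$ matrix and let $\lambda_k$ be the $k$'th largest eigenvalue of $M^TM$. There is a set $S$ of columns such that every coloring $x$ of $S$ satisfies
$$
\frac1n\|Mx\|_1\ge\Big(\frac{k}{2en}\Big)^2\sqrt{\lambda_k}.
$$
\end{lemma}

\begin{proof}
Assume $\lambda_k>0$. By the Cauchy-Binet formula, the squared $k\times k$ minors of $M$ sum to the $k$'th elementary symmetric function of the eigenvalues, which is at least $\lambda_k^k$. There are at most $(en/k)^{2k}$ minors, so some $k\times k$ submatrix $M'$ has $|\det M'|^{1/k}\ge\frac{k}{en}\sqrt{\lambda_k}$.

Let $h$ be the maximum, over sets $S$ of columns of $M'$, of the minimum of $\|M'x\|_1$ over colorings $x$ of $S$. The rounding lemma of Lov\'asz et al.~\cite{LSV}, which holds in every norm, says that each $z\in[-1,1]^k$ has an $x\in\{-1,1\}^k$ with $\|M'(x-z)\|_1\le2h$. Hence $2^k$ translates of $\{z:\|M'z\|_1\le2h\}$ cover the cube, and the volume $(4h)^k/(k!\,|\det M'|)$ of this body is at least $1$. So $h\ge\frac{k}{4e}|\det M'|^{1/k}$. The remaining rows of $M$ only increase the $\ell_1$ norm.
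\end{proof}

\subsection{Gaussian Measure}
Let $\gamma_n$ be the standard Gaussian measure and $B_2$ the Euclidean unit ball. Let $N(X,Y)$ be the least number of translates of $Y$ that cover $X$. A set $C\subseteq\R^n$ \emph{$\varepsilon$-shatters} a set $\sigma$ of coordinates if there are levels $(b_i)_{i\in\sigma}$ with the following property: for each $\sigma'\subseteq\sigma$, some $f\in C$ has $f_i\ge b_i+\varepsilon$ on $\sigma'$ and $f_i\le b_i$ on $\sigma\setminus\sigma'$. We use two known theorems.

\begin{theorem}[Rudelson and Vershynin~\cite{RV}]\label{thm:RV}
Suppose that for every $\varepsilon>0$, each set $\varepsilon$-shattered by $C\subseteq\R^n$ has size at most $v/\varepsilon$. Then $\ln N(C,\varepsilon\sqrt n\,B_2)=O(v/\varepsilon)$ for every $\varepsilon>0$.
\end{theorem}

\begin{theorem}[Artstein, Milman and Szarek~\cite{AMS}]\label{thm:AMS}
There are absolute constants $\alpha,\beta$ such that every symmetric convex body $C$, with polar $C^\circ$, satisfies $N(B_2,\alpha C^\circ)\le N(C,B_2)^\beta$.
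\end{theorem}

\begin{lemma}\label{lem:gauss}
Let $\cF$ be a set system on $n$ elements that contains all singletons and has $\herdisc(\cF)\le h$. Let $K=\{x\in\R^n:|x(F)|\le1\text{ for all }F\in\cF\}$. Then for all $s>0$,
$$
\phi(s):=-\ln\gamma_n(sK)=O\big(\min\{h^2n/s^2,\ h^4n^2/s^4\}\big).
$$
\end{lemma}

\begin{proof}
Let $C$ be the convex hull of the vectors $\pm\mathbf 1_F$, so that $K=C^\circ$. Suppose $C$ $\varepsilon$-shatters $\sigma$. For any coloring $x$ of $\sigma$ there are $f,f'\in C$ with $x_i(f_i-f'_i)\ge\varepsilon$ on $\sigma$, so $x$ has discrepancy at least $\varepsilon|\sigma|/2$. Thus $|\sigma|\le2h/\varepsilon$. Theorems~\ref{thm:RV} and~\ref{thm:AMS} give a number $a=O(h\sqrt n)$ with
\begin{equation}\label{eq:entropy}
\ln N(B_2,\delta K)\le a/\delta\qquad\text{for all }\delta>0.
\end{equation}
So $e^k$ translates of $K$, scaled by $O(h\sqrt n/k)$, cover the ball. This is the rate of decay that Theorem~\ref{thm:larsen} gives for $\sqrt{\lambda_k/m}$.

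We pass from covering to measure by the argument of Kuelbs and Li~\cite{KL}, iterated as by Li and Linde~\cite{LL}. Gaussian isoperimetry gives $\gamma_n(sK+\sqrt{2\phi(s)}B_2)\ge1/2$. By \eqref{eq:entropy}, this set is covered by at most $\exp(a\sqrt{2\phi(s)}/s)$ translates of $2sK$. No translate has larger measure than $2sK$ itself, by Anderson's inequality. Hence
$$
\phi(2s)\le1+(a/s)\sqrt{2\phi(s)}.
$$
If $s\le a$ and $\phi(s)\le64a^2/s^2$, it follows that $\phi(2s)\le64a^2/(2s)^2$. The hypothesis holds for all small $s$, since $\phi(s)$ grows only logarithmically as $s\to0$. Therefore $\phi(s)\le64a^2/s^2$ for all $s\le a$.

For $s\ge a$ we have $\phi(s)\le64$. Also, \eqref{eq:entropy} with $\delta=2a$ shows that a single translate of $2aK$ covers $B_2$, so $B_2\subseteq2aK$ by symmetry. Isoperimetry now gives,  for $r\ge0$,
$$
\gamma_n\big((25+2r)aK\big)\ge\gamma_n\big(aK+(12+r)B_2\big)\ge1-e^{-r^2/2}.
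$$
Thus $\phi(s)=O(a^4/s^4)$ for $s\ge a$.
\end{proof}

\section{Coloring a Union}
We combine Lemma~\ref{lem:gauss} with partial coloring to prove the following.

\begin{restate}{\ref{thm:upper}}
For any set systems $\cF_1,\dots,\cF_t$ on $n\ge t$ elements,
$\herdisc(\bigcup_i\cF_i)=O(\sqrt t\,\lg(2n/t))\cdot\max_i\herdisc(\cF_i)$.
\end{restate}

Royen's correlation inequality~\cite{Royen} states that $\gamma_n(K\cap K')\ge\gamma_n(K)\gamma_n(K')$ for symmetric convex sets. Rothvoss~\cite{Roth} proved that there are constants $\delta,\eta>0$ such that the following holds for all large $n$. If $K$ is a symmetric convex body with $\gamma_n(K)\ge e^{-\delta n}$ and $x\in(-1,1)^n$, then some point of $(x+K)\cap[-1,1]^n$ has at least $\eta n$ coordinates in $\{-1,1\}$.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $h=\max_i\herdisc(\cF_i)$. We may assume $h\ge1$ and add all singletons to every system. To color a set $S$, start from $x=0$. Call $i\in S$ \emph{live} if $|x_i|<1$.

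Suppose $n'$ elements are live. Let $K_1,\dots,K_t\subseteq\R^{n'}$ be the bodies of the systems restricted to them, and put $s=C h\min\{\sqrt t,(tn')^{1/4}\}$. For a large constant $C$, Lemma~\ref{lem:gauss} gives $\gamma_{n'}(sK_i)\ge e^{-\delta n'/t}$. By Royen's inequality, $\bigcap_i sK_i$ has measure at least $e^{-\delta n'}$. So we can reduce the number of live elements to at most $(1-\eta)n'$ while changing each $x(F)$ by at most $s$.

There are $O(\lg(2n/t))$ rounds with $n'\ge t$, each costing $O(h\sqrt t)$. The costs of the later rounds decrease geometrically and sum to $O(h\sqrt t)$. The last $O(1)$ live elements are rounded arbitrarily.
\end{proof}

\section{A Union with Large Hereditary Discrepancy}
We now prove the matching lower bound.

\begin{restate}{\ref{thm:lower}}
For all $2\le t\le n$, we have $U(n,t)=\Omega(\sqrt t\,\lg(2n/t))$. This is witnessed by systems with at most $n^2$ sets in total.
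\end{restate}

We rely on a lemma about \emph{random block matrices}, proved in Section~\ref{sec:random}. Such a matrix $B$ has $Q$ \emph{types} of columns, $R$ columns of each type, and at most $QR$ rows. Each row $\tau$ comes with a set of types, and we write $c\in\tau$ if $c$ is one of them. Row $\tau$ has uniform random signs in the columns of these types and zeros elsewhere. All signs are independent. Let $B^+$ be the $0/1$ matrix that marks the entries equal to $+1$.

A \emph{profile} is a vector $\mathbf k=(k_c)$ of integers between $0$ and $R$, one per type. It gives row $\tau$ the \emph{load} $s_\tau=\sum_{c\in\tau}k_c$. Tolerances $\Delta_\tau\ge\sqrt R$ are \emph{admissible} for $\mathbf k$ if every type $c$ satisfies
\begin{equation}\label{eq:adm}
\sum_{\tau:\,c\in\tau}\min\Big\{\frac1{\Delta_\tau\sqrt{s_\tau}},\ \frac{s_\tau}{\Delta_\tau^4}\Big\}\le\varepsilon_0 .
\end{equation}
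Each term is at most $\Delta_\tau^{-2}$, and it is much smaller when the load is far above or far below $\Delta_\tau^2$.

\begin{lemma}\label{lem:color}
There are absolute constants $\varepsilon_0>0$ and $\kappa\in\mathbb N$, $\kappa\ge3$, such that the following holds for all large $Q$ and $R=Q^\kappa$. Fix admissible tolerances $\Delta(\mathbf k)$ for every profile $\mathbf k$. With probability at least $0.9$, every set $S$ of columns has a coloring $x$ and a profile $\mathbf k$ with $|(B^+x)_\tau|\le2\Delta_\tau(\mathbf k)$ for all $\tau$.
\end{lemma}

\subsection{The Two Systems}
Let $L$ be a large integer and put
$$
Q=2^{6L},\qquad R=Q^\kappa,\qquad D=QR/2^{L+1},\qquad r_j=2^jD/Q^2\quad(1\le j\le L).
$$
Identify the types with the field $\F_Q$. Fix disjoint sets $I_1,\dots,I_L\subseteq\F_Q$ with $|I_j|=2^{-j}Q$. Let $\psi$ range over the $Q^2$ maps $c\mapsto\alpha c+\beta$. For a random $\psi$, the values $\psi(c)$ are uniform and pairwise independent.

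The random block matrix $B$ has a row $(\psi,j,u)$ for each $\psi$, each \emph{level} $j$ and each $0\le u<r_j$. The types of this row are those with $\psi(c)\in I_j$. Level $j$ has $2^jD$ rows, so there are at most $QR$ rows in all. Each type lies in exactly $D$ rows of each level.

The elements of $\cF$ are the columns of $B$. For each $\psi$, each $0\le u<r_L$ and each $J\subseteq\{1,\dots,L\}$, it contains the set
$$
F(\psi,u,J)=\bigcup_{j\in J}\{i:B_{(\psi,j,u\bmod r_j),\,i}=+1\}.
$$
The union is disjoint because the sets $I_j$ are.

Next, fix disjoint \emph{classes} of columns, where class $j$ has $2^jD/Q$ columns of each type. Obtain $B'$ from $B$ by negating, for every $j$, the entries in rows of level $j$ and columns of class $j$. Define the system $\cF'$, with sets $F'(\psi,u,J)$, from $B'$ in the same way. Note that $B'$ has the same distribution as $B$.

\subsection{Each System is Easy}

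\begin{lemma}\label{lem:easy}
With probability at least $0.9$, $\herdisc(\cF)=O(\sqrt D)$. The same holds for $\cF'$.
\end{lemma}

\begin{proof}
Fix a profile $\mathbf k$. Define the real number $j^*$ by $\sum_ck_c=2^{j^*}D$, with $j^*=-\infty$ if $\mathbf k=0$. For a constant $C_1\ge1$, give all rows of level $j$ the tolerance
$$
\Delta_j=C_1\sqrt D\,\max\{2^{-|j-j^*|/8},\,1/L\}.
$$
Since $R=2^{1-5L}D$, we have $\Delta_j\ge\sqrt R$. Also $\sum_j\Delta_j=O(C_1\sqrt D)$ for every profile. Each set of $\cF$ is a disjoint union of at most one row of $B^+$ per level. So by Lemma~\ref{lem:color}, it suffices to verify \eqref{eq:adm}.

The load $s_\tau$ of a random row of level $j$ has mean $\bar s_j=2^{j^*-j}D$ and variance at most $R\bar s_j$. Call the row \emph{typical} if $|s_\tau-\bar s_j|\le\bar s_j/2$, \emph{light} if $s_\tau\le2^{-L}D$, and \emph{exceptional} if it is neither. At most an $8\cdot2^{-2L}$ fraction of level $j$ is exceptional. This follows from Chebyshev's inequality when $\bar s_j\ge2^{-3L}D$, and from Markov's inequality otherwise.

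Fix a type $c$ and consider the contribution of level $j$ to \eqref{eq:adm}.
\begin{itemize}
\item There are at most $8\cdot2^{-L}D$ exceptional rows, each contributing at most $L^2/D$.
\item At most $D$ light rows contain $c$, each contributing at most $2^{-L}L^4/D$.
\item At most $D$ typical rows contain $c$. Each contributes $O(2^{-3|j-j^*|/8}/(C_1D))$, by the first term of the minimum if $j\le j^*$ and by the second if $j>j^*$.
\end{itemize}
The total over all levels is $O(L^52^{-L}+1/C_1)$. This is at most $\varepsilon_0$ when $C_1$ and $L$ are large.
\end{proof}

\subsection{The Union is Hard}
Let $M_j$ be the submatrix of $B$ with the rows of level $j$ and the columns of class $j$. It is square, of order $n_j=2^jD$. The matrix $B^+-B'^+=(B-B')/2$ consists of the blocks $M_1,\dots,M_L$ and zeros. We find many large eigenvalues in these blocks by the trace method of Chazelle and Lvov~\cite{CL}.

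\begin{lemma}\label{lem:flat}
With probability at least $0.9$, there are at least $L/2$ levels $j$ for which $M_j^TM_j$ has at least $n_j/240$ eigenvalues that are at least $D/2$.
\end{lemma}

\begin{proof}
Each column of $M_j$ has $D$ non-zero entries, so $\tr M_j^TM_j=n_jD$. The number of non-zero entries in a random row has mean $D$ and variance at most $2^jD^2/Q\le D^2$. Hence the squares of these numbers sum to at most $2n_jD^2$. The expected square of an off-diagonal entry of $M_j^TM_j$ is the number of rows in which both columns are non-zero. It follows that $\E\tr(M_j^TM_j)^2\le3n_jD^2$.

By Markov's inequality, with probability at least $0.9$ we have $\sum_j\tr(M_j^TM_j)^2/(n_jD^2)\le30L$. In that case at least half of the terms are at most $60$. For such a level, the eigenvalues that are at least $D/2$ sum to at least $n_jD/2$. By Cauchy-Schwarz, there are at least $(n_jD/2)^2/(60n_jD^2)=n_j/240$ of them.
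\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $q$ be the largest power of two with $2q\le t$. Let $H$ be the Sylvester-Hadamard matrix of order $q$ with each $-1$ replaced by $0$, and view its rows as sets $H_1,\dots,H_q$. Since $H$ is a rank-one perturbation of half a Hadamard matrix, at least $q/2$ eigenvalues of $H^TH$ are at least $q/4$. (For $q=1$ this is immediate.) If $n/t$ is bounded by a constant, take the systems $\{H_1\},\dots,\{H_q\}$. Their union has hereditary discrepancy $\Omega(\sqrt q)$ by Lemma~\ref{lem:l1}. Here and below we pad with unused elements and repeated systems.

Otherwise let $L$ be the largest integer with $qQR\le n$, so that $L=\Omega(\lg(2n/t))$. Fix $B$ such that the conclusion of Lemma~\ref{lem:flat} and both conclusions of Lemma~\ref{lem:easy} hold. Take $q$ copies of each element, and define the $2q$ systems
$$
\cF_a=\{H_a\times F:F\in\cF\},\qquad\cF'_a=\{H_a\times F:F\in\cF'\},\qquad1\le a\le q.
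$$
They have at most $2q4^LD\le n^2$ sets in total. Each has hereditary discrepancy $O(\sqrt D)$. Indeed, the copies of an element that are indexed by $H_a$ can be paired up and given opposite colors, which leaves at most one copy of each element.

For each level $j$ provided by Lemma~\ref{lem:flat}, at least a $1/480$ fraction of the singular values of $H\otimes M_j$ are at least $\sqrt{qD/8}$. Lemma~\ref{lem:l1} gives a set $S_j$ of copies of class-$j$ elements with the following property. For every coloring of $S_j$, the rows of $H\otimes M_j$ have average absolute value $\Omega(\sqrt{qD})$. The sets $S_j$ are disjoint. Let $x$ be any coloring of their union.

Let $y_j(a,\psi,u)$ be the value of row $(a,(\psi,j,u\bmod r_j))$ of $H\otimes M_j$ on the class-$j$ part of $x$. For uniformly random $(a,\psi,u)$, this is a uniformly random row. So some $(a,\psi,u)$ has $\sum_j|y_j|=\Omega(L\sqrt{qD})$. Taking for $J$ either the levels with $y_j>0$ or those with $y_j<0$, we get
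$$
\big|x(H_a\times F(\psi,u,J))-x(H_a\times F'(\psi,u,J))\big|=\Big|\sum_{j\in J}y_j\Big|=\Omega(L\sqrt{qD}).
$$
One of these two sets has imbalance $\Omega(L\sqrt{qD})$. Hence $U(n,t)=\Omega(L\sqrt q)$.
\end{proof}

\section{Coloring Random Block Matrices}\label{sec:random}
This section proves Lemma~\ref{lem:color}. For a fixed set $S$ we use a second moment computation of the kind known for random matrices with independent entries~\cite{APZ,AN}. Its success probability is far too small for a union bound over $S$. We therefore show that every $S$ has nearly valid colorings, and then repair one of them.

Throughout, $n=QR$. The notation $\Ot$ hides factors $Q^{O(1)}$ whose exponents do not depend on $\kappa$. We choose $\kappa$ last, so any fixed positive power of $R$ dominates these factors. We write $\|\cdot\|$ and $\|\cdot\|_F$ for the spectral and Frobenius norms.

\subsection{Nearly Valid Colorings}

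\begin{lemma}\label{lem:near}
With probability $1-o(1)$, we have $\|B\|=O(\sqrt n)$ and the following holds for every set $S$. Let $k_c$ be the number of columns of type $c$ in $S$, and let $\Delta=\Delta(\mathbf k)$. There is a random coloring $x$ of $S$ and a decomposition $Bx=y+z$ such that $|y_\tau|\le2\Delta_\tau$ for all $\tau$, and
$$
\E\|z\|_2^2=\Ot(R^{7/4}),\qquad\|\E xx^T\|_F=\Ot(R^{1/2}).
$$
\end{lemma}

\begin{proof}
Fix $S$. Let $f:\R\to[0,1]$ be smooth and even, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Give a coloring $x$ of $S$ the weight $w(x)=\prod_\tau f((Bx)_\tau/\Delta_\tau)$. Rows with $s_\tau=0$ and types with $k_c=0$ may be ignored. The mean $\bar w=\E_Bw(x)$ does not depend on $x$.

For two colorings $x,x'$, let $\rho_c$ be the average of $x_ix'_i$ over the columns of type $c$ in $S$. Put
$$
\xi=\sum_ck_c\rho_c^2,\qquad\rho_\tau=\frac1{s_\tau}\sum_{c\in\tau}k_c\rho_c .
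$$
By Cauchy-Schwarz, $\langle x,x'\rangle^2\le n\xi$ and $\rho_\tau^2\le\sum_{c\in\tau}k_c\rho_c^2/s_\tau$.

\emph{One row.} Suppose first that row $\tau$ has standard Gaussians in place of signs. Its factor in $w(x)$ has mean $p\ge\gamma_1([-\Delta_\tau/\sqrt{s_\tau},\Delta_\tau/\sqrt{s_\tau}])$. Hence $p=\Omega(Q^{-1/2})$, and for an absolute constant $C_0$,
$$
1/p-1\le C_0\min\{\sqrt{s_\tau}/\Delta_\tau,\ s_\tau^2/\Delta_\tau^4\}.
$$
The values of the row on $x$ and $x'$ are Gaussians with correlation $\rho_\tau$. Since $f$ is even, its Hermite expansion has no odd terms. The product of the two factors therefore has mean at most $p^2+\rho_\tau^2(p-p^2)$.

Now replace the Gaussians by signs, one at a time. The first three moments agree, so Taylor's theorem shows that both means change by $O(s_\tau/\Delta_\tau^4)=O(Q/R)$. Thus for signs, the mean of the product divided by the product of the means is at most $1+(1/p-1)\rho_\tau^2+\Ot(1/R)$.

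\emph{All rows.} Set $\varepsilon_0=1/(8C_0)$. Multiplying over the at most $QR$ rows and using \eqref{eq:adm}, we get
$$
\E_B[w(x)w(x')]\le\bar w^2\exp\big(\Ot(1)+\xi/8\big).
$$
Let $x,x'$ be independent and uniform, and define $Z=\E_xw(x)$ and $Z_2=\E_{x,x'}[w(x)w(x')e^{\xi/8}]\ge Z^2$. The variables $\sqrt{k_c}\rho_c$ are independent normalized sums of signs, so $\E e^{\xi/4}\le2^{Q/2}$. Therefore $\E_BZ_2\le\Gamma\bar w^2$ with $\ln\Gamma=\Ot(1)$.

Let $G$ be the event that $Z>0$ and $Z_2\le4\Gamma Z^2$. Outside $G$ we have $Z\le\sqrt{Z_2/(4\Gamma)}$, so $\E[Z\mathbf 1_{G^c}]\le\bar w/2$. Also $\E[Z\mathbf 1_G]\le\bar w\sqrt{\Gamma\Pr[G]}$. As $\E Z=\bar w$, we get $\Pr[G]\ge1/(4\Gamma)$. The usual net argument gives $\|B\|=O(\sqrt n)$ with probability at least $1-e^{-n}$. Call a matrix \emph{good} for $S$ if it satisfies this bound and $G$. Good matrices have probability at least $1/(8\Gamma)$.

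\emph{All sets.} The matrix $B$ has at most $n^2$ random signs. Apply McDiarmid's inequality to its Hamming distance from the good matrices. The lower tail shows that this distance has mean at most $n\sqrt{\ln(8\Gamma)}$. The upper tail shows that it exceeds its mean by $n^{3/2}$ with probability at most $e^{-2n}$. A union bound over the $2^n$ sets shows that, with probability $1-o(1)$, every $S$ has a good matrix $B_0$ such that $E=B-B_0$ satisfies
$$
\|E\|_F=\Ot(R^{3/4}),\qquad\|E\|\le\|B\|+\|B_0\|=\Ot(R^{1/2}).
$$
Draw $x$ with probability proportional to its weight under $B_0$. Put $y=B_0x$, $z=Ex$ and $\Sigma=\E xx^T$. Then $|y_\tau|\le2\Delta_\tau$. For two independent draws, $G$ says that $\E e^{\xi/8}\le4\Gamma$. By Jensen's inequality, $\|\Sigma\|_F^2=\E\langle x,x'\rangle^2\le8n\ln(4\Gamma)=\Ot(R)$. Finally,
$$
\E\|z\|_2^2=\tr(E^TE\Sigma)\le\|E\|\,\|E\|_F\,\|\Sigma\|_F=\Ot(R^{7/4}).\qedhere
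$$
\end{proof}

\subsection{Degenerate Rows}
To cancel $z$, we need the rows to be well conditioned on $S$. This can fail, since $S$ may be chosen so that two rows agree on it. We show that only a few rows are affected.

Let $\hat B$ be $B$ with $Q$ extra rows, the indicator vectors of the types. Let $g_i$ be its $i$'th column, and put $\mu=Q^{-6}$.

\begin{lemma}\label{lem:deg}
With probability $1-o(1)$, the following holds for every type $c$ and every set $S_c$ of at least $\mu R$ columns of type $c$. There is a set $T_c$ of $\Ot(1)$ rows of $B$ such that every vector $\lambda$ indexed by the rows of $\hat B$ satisfies
$$
\Big(\sum_{\tau\notin T_c:\,c\in\tau}\lambda_\tau^2\Big)^{1/2}\le\Ot(1)\cdot\Big(\frac1R\sum_{i\in S_c}|\langle g_i,\lambda\rangle|+\frac{\|\lambda\|_1}{\sqrt R}\Big).
$$
The sum on the left is over rows of $B$.
\end{lemma}

\begin{proof}
The columns of type $c$ are independent copies of a vector $g$ with entries in $\{0,\pm1\}$. Let $\varphi(v)=\max\{1-|v|,0\}$ and $\Lambda=\sqrt R/Q^8$. By symmetrization and the contraction principle~\cite{LT},
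$$
\E\sup_{\|\lambda\|_1\le\Lambda}\Big|\frac1R\sum_{i\text{ of type }c}\varphi(\langle g_i,\lambda\rangle)-\E\varphi(\langle g,\lambda\rangle)\Big|=O\Big(\Lambda\sqrt{\frac{\ln n}R}\Big)=o(\mu/Q).
$$
So with probability $1-o(1)$, the supremum is at most $\mu/4$ for all types. Assume this, and consider the symmetric convex set
$$
\mathcal D=\Big\{\lambda:\|\lambda\|_1\le\Lambda,\ \sum_{i\in S_c}|\langle g_i,\lambda\rangle|\le|S_c|/2\Big\}.
$$
For $\lambda\in\mathcal D$, the empirical average of $\varphi$ is at least $\mu/2$. Hence
\begin{equation}\label{eq:small}
\Pr_g\big[|\langle g,\lambda\rangle|<1\big]\ge\mu/4 .
\end{equation}
Let $\ell=64/\mu^2$. Let $T_c$ consist of the rows $\tau$ of $B$ with $c\in\tau$ such that $|\lambda_\tau|\ge\ell$ for some $\lambda\in\mathcal D$.

We claim that $|T_c|<\ell$. Otherwise take $\ell$ such rows and average their witnesses with random signs. The average lies in $\mathcal D$, and each of the $\ell$ coordinates has absolute value at least $1$ with probability at least $1/2$. So some $\lambda\in\mathcal D$ has at least $\ell/2$ such coordinates. By the Littlewood-Offord inequality of Erd\H{o}s~\cite{Erdos}, the probability in \eqref{eq:small} is then at most $\sqrt{2/\ell}<\mu/4$, a contradiction.

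Now let $\lambda\in\mathcal D$, and let $\sigma$ be the left side of the claimed inequality. The coefficients that make up $\sigma$ are smaller than $\ell$ in absolute value. Condition on the other coordinates of $g$. By the Berry-Esseen theorem, the probability in \eqref{eq:small} is $O(\ell/\sigma)$. Hence $\sigma=O(\ell/\mu)=\Ot(1)$. A general $\lambda$ is handled by scaling it to the boundary of $\mathcal D$.
\end{proof}

\subsection{The Final Coloring}

\begin{proof}[Proof of Lemma~\ref{lem:color}]
Assume the conclusions of Lemmas~\ref{lem:near} and~\ref{lem:deg}, and let $S_0$ be the set to be colored. Obtain $S$ by discarding every type that has fewer than $\mu R$ columns in $S_0$. Let $\mathbf k$ be the profile of $S$, let $\Delta=\Delta(\mathbf k)$, and let $x$ be the random coloring from Lemma~\ref{lem:near}. Until the last step we restrict all matrices to the columns in $S$.

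\emph{Making the degenerate rows vanish.} Let $V$ be the span of the type indicators and of the rows in the sets $T_c$, over the types $c$ of $S$. Its dimension is $d=\Ot(1)$. Take an Auerbach basis $v_1,\dots,v_d$ of $V$ for the $\ell_1$ norm. That is, $\|v_j\|_1=1$, and every $v\in V$ has coefficients of absolute value at most $\|v\|_1$.

At most $dR^{3/4}$ coordinates exceed $R^{-3/4}$ in absolute value in some $v_j$. Let $\bar x$ be $x$ with these coordinates set to zero. The remaining part of $v_j$ has squared length at most $R^{-3/4}$, so $\E\langle v_j,\bar x\rangle^2=\Ot(R^{-1/4})$. By Markov's inequality, we can fix an outcome with $\|z\|_2=\Ot(R^{7/8})$ and
$$
|\langle v,\bar x\rangle|\le\theta\|v\|_1\quad\text{for all }v\in V,\qquad\text{where }\theta=\Ot(R^{-1/8}).
$$
By the Hahn-Banach theorem, there is an $x^{(1)}$ orthogonal to $V$ with $\|x^{(1)}-\bar x\|_\infty\le\theta$. Then $\|x^{(1)}-x\|_2=\Ot(R^{3/8})$. Since $\|B\|=\Ot(R^{1/2})$, we can write
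$$
\hat Bx^{(1)}=y'+z',\qquad|y'_\tau|\le2\Delta_\tau,\qquad\|z'\|_2=\Ot(R^{7/8}),
$$
with $y'$ and $z'$ equal to zero on every row that lies in $V$. These rows include the type indicators and the rows that vanish on $S$.

\emph{Cancelling the error.} Every row in the support of $z'$ contains a type $c$ of $S$ and lies outside $T_c$. Sum Lemma~\ref{lem:deg} over the types of $S$. After enlarging $\theta$ by a factor $\Ot(1)$, we get
$$
\langle z',\lambda\rangle\le\theta\big(\|\hat B^T\lambda\|_1+\sqrt R\,\|\lambda\|_1\big)\qquad\text{for all }\lambda.
$$
The right side is the support function of $\{\hat Bu+e:\|u\|_\infty\le\theta,\ \|e\|_\infty\le\theta\sqrt R\}$. So $z'=\hat Bu+e$ for some such $u$ and $e$. Put $x^{(2)}=(x^{(1)}-u)/(1+2\theta)$. This vector lies in $[-1,1]^S$ and satisfies
$$
\hat Bx^{(2)}=\frac{y'+e}{1+2\theta},\qquad\|e\|_\infty=\Ot(R^{3/8}),\qquad\|x^{(2)}-x\|_1=\Ot(R^{7/8}).
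$$

\emph{Rounding.} Extend $x^{(2)}$ by zeros to $S_0$. Round its coordinates independently to $\pm1$, preserving their means. The variances sum to at most $\mu QR+\Ot(R^{7/8})\le2R/Q^5$. By Bernstein's inequality and a union bound, some outcome $x^*$ changes every row of $\hat B$ by $O(\sqrt{R\ln n/Q^5}+\ln n)$. Hence $|(Bx^*)_\tau|\le2\Delta_\tau+\sqrt R/Q$, and the sum of $x^*$ over any type is at most $\sqrt R/Q$ in absolute value.

Finally, $2(B^+x^*)_\tau$ equals $(Bx^*)_\tau$ plus the sums of $x^*$ over the at most $Q$ types of $\tau$. As $\Delta_\tau\ge\sqrt R$, we conclude that $|(B^+x^*)_\tau|\le2\Delta_\tau$.
\end{proof}

\section{Permutations}
In this section we prove our result on permutations.

\begin{restate}{\ref{thm:perm}}
For all $3\le k\le n$, the largest value of $\disc_2$ for the $kn$ prefixes of $k$ permutations of $n$ elements is $\Theta(\sqrt{k\lg(2n/k)})$.
\end{restate}

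\paragraph{Upper Bound.}
Let $A$ be the incidence matrix, with $m=kn$ rows. Suppose $x\in[-1,1]^n$ has $n'$ live coordinates, and let $\lambda_i$ be the eigenvalues of $A'^TA'$, where $A'$ consists of the live columns. Larsen's procedure \textbf{PartialColor}~\cite{Larsen} halves the number of live coordinates and increases $\|Ax\|_2^2$ by at most $4n'\lambda_{\lfloor n'/4\rfloor+1}$.

Cut each permutation after every $8k$'th live element. This writes $A'$ as a matrix of rank at most $n'/8$ plus a $0/1$ matrix with at most $\min\{8k,n'\}$ ones per row. Hence $\sum_{i>n'/8}\lambda_i\le m\min\{8k,n'\}$, and the increase is $O(m\min\{k,n'\})$. Summing over the rounds gives $\|Ax\|_2^2=O(mk\lg(2n/k))$.

\paragraph{Lower Bound.}
We use the three permutations of Newman et al.~\cite{NNN}, with a martingale argument in the spirit of Franks~\cite{Franks}. For $\rho\in\F_3$, order the strings $e\in\F_3^N$ lexicographically by $e+(\rho,\dots,\rho)$, with $0<1<2$. Given a coloring $x$, let $z_\rho(e)$ be its sum over the prefix that ends at $e$. Let $y(u)$ be its sum over the strings that begin with $u$, and let $Y_s$ be the average of $y(u)^2$ over $u\in\F_3^s$.

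\begin{lemma}\label{lem:three}
For uniform $e$, we have $4\sum_\rho\E z_\rho(e)^2+9\ge\frac23\sum_{s=0}^NY_s$.
\end{lemma}

\begin{proof}
Let $y_s^\pm=y(e_1,\dots,e_{s-1},e_s\pm1)$. The strings counted by $y_s^+$ precede $e$ in one of the three orders, and those counted by $y_s^-$ precede it in two. Also $\sum_s(y_s^++y_s^-)=y(\emptyset)-x_e$. Therefore
$$
\sum_\rho z_\rho(e)-\tfrac32x_e=\tfrac32y(\emptyset)+\tfrac12\sum_{s=1}^N(y_s^--y_s^+).
$$
The terms $y_s^--y_s^+$ are martingale differences, and $\E(y_s^--y_s^+)^2=3Y_s-Y_{s-1}/3$. So the right side has mean square
$$
\tfrac94Y_0+\tfrac14\sum_{s=1}^N(3Y_s-Y_{s-1}/3)\ge\tfrac23\sum_{s=0}^NY_s.
$$
Apply Cauchy-Schwarz to the four terms on the left.
\end{proof}

Let $b\ge1$ be the largest integer such that $q=(3^b-1)/2$ satisfies $3q\le k$. Let $T\ge0$ be the largest integer with $3^{b+T}\le n$. The elements are the pairs $(p,w)\in\F_3^b\times\F_3^T$. Choose one non-zero vector $a$ from each of the $q$ one-dimensional subspaces of $\F_3^b$. For each $a$, identify the elements with $\F_3^{b+T}$ by a linear bijection whose first $T+1$ coordinates are $(\langle a,p\rangle,w)$. Take the three orders above under this identification.

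Let $P$ be the incidence matrix of the $3q$ affine hyperplanes of $\F_3^b$. A point lies in $q$ of them, and two distinct points lie in $q-3^{b-1}$ common ones. So every eigenvalue of $P^TP$ is at least $3^{b-1}$.

Fix a coloring $x$, a length $0\le s\le T$ and a string $u\in\F_3^s$. Let $v_u(p)$ be the sum of $x_{(p,w)}$ over all $w$ that begin with $u$. This is an odd integer, so $\|Pv_u\|_2^2\ge3^{2b-1}$. The average of $Y_{s+1}$ over the choices of $a$ equals the average of $\|Pv_u\|_2^2/(3q)$ over $u$, which is $\Omega(3^b)$. By Lemma~\ref{lem:three}, the mean square $\sigma^2$ of all prefix sums satisfies $12\sigma^2+9=\Omega(3^b(T+1))$. Prefixes of odd length give $\sigma^2\ge1/2$, and so $\sigma^2=\Omega(k\lg(2n/k))$.

To reach exactly $n$ elements and $k$ permutations, append the missing elements to the end of each order and add arbitrary permutations. The original prefixes make up at least $1/12$ of all prefixes. This completes the proof of Theorem~\ref{thm:perm}.

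\end{document}
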